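\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsthm,amsmath,amssymb,mathtools,bm}

\newcommand{\C}{\mathcal{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Lin}{\textup{Lin}}
\newcommand{\MRRW}{\textup{MRRW}}
\newcommand{\LP}{\textup{LP}}
\newcommand{\cube}[1]{\{0,1\}^{#1}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bc}{\bm{c}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\bin}{bin}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title{Below the Linear Programming Bound:\\ Binary Linear Codes of Low Rate}
\author{Claude}
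\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
At relative distance $(1-\ve)/2$, the MRRW bound on the rate of binary codes has
order $\ve^2\log(1/\ve)$. It was recently improved, but Delsarte's linear
program cannot lower it by more than $O(\ve^4\log(1/\ve))$. We show that
{\em linear} codes lie $\Omega(\ve^{7/2}\log(1/\ve))$ below the MRRW bound, and
therefore also that far below the optimum of Delsarte's program, for all $\ve$ in
an explicit sequence of intervals tending to $0$.

The proof has two parts. The weights of a code that nearly meets the MRRW bound
must correlate with an arithmetic progression of difference about $\pi/\ve$.
For a linear code this is impossible when $\pi/\ve$ narrowly misses a power of two.
\end{abstract}

\section{Introduction}\label{section:introduction}

How large can the rate of a binary code of relative distance $\delta$ be? In
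terms of ratio, the known answers are furthest apart at low rate. Write
$\delta=(1-\ve)/2$ with $\ve$ small. Random linear codes achieve rate
$\Theta(\ve^2)$ \cite{gilbert,varshamov}. In the other direction, McEliece,
Rodemich, Rumsey and Welch \cite{mrrw} used Delsarte's linear program
\cite{delsarte} to bound the rate by
\[
    \RR_{\MRRW}(\delta)=h\Big(\frac{1-\sqrt{1-\ve^2}}{2}\Big)
    =\Big(\frac12+o(1)\Big)\ve^2\log_2\frac1\ve ,
\]
where $h$ is the binary entropy function. Their bound stood until 2026
\cite{openai,ag}. Salmon \cite{salmon} then computed the exact exponent
$\RR_{\LP}(\delta)$ of Delsarte's program. His formula shows that little can be
gained from it at low rate:
\begin{equation}\label{eq:lp_vs_mrrw}
    \RR_{\LP}(\delta)=\RR_{\MRRW}(\delta)-O\big(\ve^4\log(1/\ve)\big).
\end{equation}

Loyfer and Linial \cite{ll} proposed to go further for linear codes, by using
the fact that they are closed under addition. We carry this out at low rate. Our
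main result gives, on a sequence of intervals of values of $\ve$,
\[
    \RR^{\Lin}(\delta)\le\RR_{\LP}(\delta)-c\,\ve^{7/2}\log(1/\ve).
\]
Thus on these intervals linearity is worth more than all the remaining strength
of Delsarte's program, by a factor of order at least $\ve^{-1/2}$.

The reason is arithmetic. If a code is almost extremal for Delsarte's program,
then its weight distribution oscillates with period about $\pi/\ve$. Linear codes
can easily have a period that is {\em exactly} a power of two, as Reed--Muller
codes do. We show that a period that is only {\em close} to a power of two forces
many dual words of low weight. We then use a contour integral to turn this into
a bound on the rate.

We do not close the gap between the lower and upper bounds. The leading term
$\frac12\ve^2\log_2(1/\ve)$ is unchanged, our intervals are short, and the
constant $c$ is very small.

\subsection{Related Work}

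Coregliano, Jeronimo and Jones \cite{cjj} and Loyfer and Linial \cite{ll}
introduced hierarchies of linear programs for linear codes. Dual solutions that
match the MRRW bound to leading order at low rate were found for balanced codes
\cite{cjjll}. Like these hierarchies, our argument looks at the span of several
codewords, about $\log_2(1/\ve)$ of them, but it is not phrased as a dual
solution. The bounds in \cite{openai,ag,salmon} hold for all codes and do not go
below $\RR_{\LP}$.

Several ideas are borrowed. That extremal codes obey arithmetic constraints goes
back to Lloyd \cite{lloyd}. Repeated differencing of the weight function is
Ward's tool in the theory of divisible codes \cite{ward}. Its analytic form is
the Gowers norm \cite{gowers}, which Viola and Wigderson \cite{vw} applied to
modular sums of independent bits. Modular sums over linear spaces are studied in
\cite{lrtv,mz}. Potential theory is used in \cite{openai,salmon} to find the
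limits of linear programming; here we use it to construct a certificate.
Section \ref{section:negative} uses a polynomial from \cite{mrrw}.

\subsection{Organization of this Paper}

Section \ref{section:preliminaries} fixes notation. In Section
\ref{section:bounds} we state the theorem and deduce it from five propositions.
Section \ref{section:divisibility} proves the first one, which is where linearity
is essential. Section \ref{section:negative} deals with codewords of weight above
$n/2$, and Section \ref{section:multiplier} analyzes the certificate. Two routine
calculations, including \eqref{eq:lp_vs_mrrw}, are left to the appendix.

\section{Notation and Preliminaries}\label{section:preliminaries}

\subsection{General}

Throughout, $\ve$ is smaller than a suitable absolute constant, and the constants
in $O(\cdot)$ are absolute. The length $n$ is large in terms of all other
parameters, and $o(n)$ refers to $n\to\infty$ with those fixed. The letter
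$\gamma$ stands for positive numbers that do not depend on $n$ or on the code,
and may change between occurrences. We write $\E[X;A]$ for $\E[X\cdot\mathbf 1_A]$.

We use two facts from analysis. The first is the two-constants theorem
\cite[Section 4.3]{ransford}. Let $f$ be analytic on a closed half-disc of radius
$\eta$, with $|f|\le A_1$ on the diameter and $|f|\le A_2$ on the arc, where
$A_1\le A_2$. Then
\begin{equation}\label{eq:two_constants}
    |f|\le A_1^{5/6}A_2^{1/6}\quad\text{within distance $\eta/10$ of the center,}
\end{equation}
because there the arc has harmonic measure at most
$\frac4\pi\arctan\frac1{10}<\frac16$. The second is a form of Laplace's method,
proved in the appendix.

\begin{lemma}\label{lemma:laplace}
For every $Q\ge1$ the following holds once $X$ is large enough. Let
$\Theta,A:[-\pi,\pi]\to\mathbb C$ be continuous. Suppose that
\[
    \re\Theta(\varphi)\le-\varphi^2/Q,\qquad
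    |\Theta(\varphi)+v\varphi^2|\le Q|\varphi|^3,\qquad |A(\varphi)|\le X^3
\]
for all $\varphi$ and some real $v\le Q$. Suppose also that $A(0)\in[1/Q,Q]$ and
$|A(\varphi)-A(0)|\le Q|\varphi|$ for $|\varphi|\le1$. Then
$\re\int_{-\pi}^{\pi}e^{X\Theta}A\,d\varphi\ge Q^{-2}X^{-1/2}$.
\end{lemma}

\subsection{The Boolean Hypercube}

A function on $\cube n$ is expanded as $f=\sum_{\bc}\hat f(\bc)\chi_{\bc}$, where
$\chi_{\bc}(\bu)=(-1)^{\langle\bc,\bu\rangle}$. The {\em bias} of a vector of
Hamming weight $|\bu|$ is $b(\bu)=1-2|\bu|/n$. The Krawtchouk polynomials
$K_w=\sum_{|\bc|=w}\chi_{\bc}$ have the generating function
\[
    e_z(\bu)\coloneqq(1+z)^{n-|\bu|}(1-z)^{|\bu|}=\sum_{w=0}^nK_w(\bu)z^w .
\]
Let $\bin(x)$ be the fraction of the cube that has bias $x$. If $b(\bu)=x$, then
$\bin(x)e_x(\bu)$ is the probability that a binomial variable with mean $|\bu|$
equals its mean. Hence
\begin{equation}\label{eq:mode}
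    \bin(x)\,e_x(\bu)\ge\frac1{n+1}\qquad\text{if } b(\bu)=x.
\end{equation}

\subsection{Codes}

Let $A^{\Lin}(n,d)$ be the largest size of a subspace of $\mathbb F_2^n$ whose
nonzero words all have weight at least $d$, and put
\[
    \RR^{\Lin}(\delta)=\limsup_{n\to\infty}\frac1n\log_2A^{\Lin}(n,\lceil\delta n\rceil).
\]
The exponent $\RR_{\LP}(\delta)$ is defined in the same way from the optimum of
Delsarte's program. A linear code $\C$ has relative distance at least $(1-\ve)/2$
exactly when $b(\bu)\le\ve$ for all nonzero $\bu\in\C$. We assume no lower bound
on $b(\bu)$.

Unless stated otherwise, $\E$ and $\Pr$ refer to a uniform $\bu\in\C$. We have
$\E f=\sum_{\bc\in\C^\perp}\hat f(\bc)$. In particular $\E K_w=B_w$, the number
of words of weight $w$ in the dual code $\C^\perp$.

\section{New Upper Bounds}\label{section:bounds}

\begin{theorem}\label{thm:main}
There are absolute constants $c,\ve_0>0$ with the following property. Let
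$0<\ve<\ve_0$, and let $j,k$ be positive integers such that $2^j\le\ve^{-5/4}$ and
\begin{equation}\label{eq:window}
    \frac{2^{-j/2}\ve}{200}\le\Big|\ve-\frac{2\pi k}{2^j}\Big|\le\frac{2^{-j/2}\ve}{100}.
\end{equation}
Then for $\delta=(1-\ve)/2$,
\[
    \RR^{\Lin}(\delta)\le\big(1-c\,2^{-3j/2}\big)\,\RR_{\MRRW}(\delta).
\]
\end{theorem}

Since $2^{-3j/2}\ge\ve^{15/8}$, equation \eqref{eq:lp_vs_mrrw} shows that for
small $\ve$ this bound is below $\RR_{\LP}(\delta)$. The gain is largest for
$k=1$, where $2^{-j}$ has order $\ve$.

\begin{corollary}\label{cor:main}
There is an absolute constant $c'>0$ such that for all large $j$ and all $\ve$ with
\[
    1+\frac{2^{-j/2}}{199}\le\frac{2^j\ve}{2\pi}\le1+\frac{2^{-j/2}}{100},
\]
we have
$\RR^{\Lin}\big(\frac{1-\ve}2\big)\le\RR_{\LP}\big(\frac{1-\ve}2\big)-c'\ve^{7/2}\log(1/\ve)$.
\end{corollary}

\subsection{The ingredients}

Fix $\ve,j,k$ as in the theorem, and set
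\begin{gather*}
    s=2^{-j/2},\qquad p=\frac{\ve^2}4,\qquad \eta=\frac{\ve s}{400},\qquad
    \varphi_0=\frac{s}{8000},\qquad \xi=s^{5/2},\\
    \mu=\frac{\eta^2\varphi_0}{10\pi},\qquad
    \rho=\sqrt{\ve^2+\mu/2},\qquad \bar a=\frac{\ve+\rho}2 .
\end{gather*}
The hypotheses give $\ve^{5/8}\le s\le\ve^{1/2}$, so $s$ is small and
$\ve^2\le s^{16/5}$. The number $\mu$ measures our gain. It is an absolute
constant times $\ve^2s^3$, so it is much larger than $\ve^4$.

From now on $\C$ is a linear code of length $n$ with
\begin{equation}\label{eq:assumption}
    b(\bu)\le\ve\ \text{ for all }\bm 0\ne\bu\in\C,
    \qquad
    \frac1n\ln|\C|\ge p\ln\frac ep-\frac\mu8\ln\frac1p .
\end{equation}
We will show that no such code exists for large $n$. This proves Theorem
\ref{thm:main}, because
\begin{equation}\label{eq:mrrw_expansion}
    \RR_{\MRRW}(\delta)\ln2=p\ln(e/p)+O\big(\ve^4\log(1/\ve)\big).
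\end{equation}

Let $\B$ be the set of nonzero codewords with $b(\bu)\ge-(1+\xi)\ve$, and let $m$
be the largest even integer not exceeding $\ve^2n/100$. Define
\[
    F(z)=\E[e_z(\bu);\B],\qquad
    G=\max_{0\le a\le\rho}F(a),\qquad
    W=\sum_{w\le m}B_w\Big(\frac\ve{10}\Big)^w,\qquad
    \Omega=\max(G,W).
\]
Note that $\Omega\ge W\ge1$. We never estimate $\Omega$ directly. All our bounds
are relative to it, and together they give $\Omega\le e^{-\gamma n}\Omega$.

The first proposition rules out a near miss of a dyadic period.

\begin{proposition}\label{prop:resonance}
We have $\Pr(|b(\bu)|\ge\ve/2)\le e^{-m}W$. Moreover, if
$\theta=2\pi k/2^j+\beta$ with $|\beta|\le\ve s/80$, then
\[
    \big|\E\,e^{i\theta nb(\bu)}\big|\le3e^{-n\beta^2/4}\,W .
\]
\end{proposition}

The second one controls $F$ on the negative axis, with a small loss.

\begin{proposition}\label{prop:negative}
For $-\rho\le a\le0$ we have $F(a)\le e^{\mu n/4}\,\Omega$.
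\end{proposition}

Proposition \ref{prop:resonance} makes $F$ unusually small on two short arcs of
the circle $|z|=\rho$, around $\pm i\rho$. We exploit this by multiplying $F$ by a
function that is unusually large there.

\begin{definition}\label{def:multiplier}
For $-\pi\le\varphi\le\pi$ and $|z|<\rho$, let
\[
    g(\varphi)=\frac{\eta^2}{10}
    \max\Big(0,\,1-\frac{\big||\varphi|-\pi/2\big|}{\varphi_0}\Big),
    \qquad
    J(z)=\frac1{2\pi}\int_{-\pi}^{\pi}
    \frac{\rho e^{i\varphi}+z}{\rho e^{i\varphi}-z}\,g(\varphi)\,d\varphi .
\]
The \textbf{multiplier} is $M(z)=e^{nN(z)}=\sum_lM_lz^l$, where
\[
    N(z)=\frac{\mu z}{4\rho}+\frac{z^2}{4(1-\rho^2)}+J(z).
\]
We put $\nu(r)=rN'(r)$ and $\lambda=\nu(\rho)$.
\end{definition}

The Fourier series of $g$ converges absolutely. So $J$ extends continuously to
$|z|\le\rho$, with $\re J(\rho e^{i\varphi})=g(\varphi)$. It is even, real on the
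real axis, and analytic near $\pm\rho$. Also $J(0)=\mu$ and $J(\rho)=0$.

\begin{lemma}\label{lemma:multiplier}
For $|z|\le\rho$ we have $|M(z)|\le M(|z|)$. On $[0,\rho]$ the function $\nu$ is
strictly increasing, $N(r)=r^2/4+O(\mu)$ and $\nu(r)=r^2/2+O(\mu)$. Finally,
\[
    2p-\mu\le\lambda\le2p-\mu/3 .
\]
\end{lemma}

Our certificate has degree about $\lambda n$, whereas that of \cite{mrrw} has
degree about $2pn$. This is the source of the improvement.

\begin{definition}
Let $L$ be the largest odd integer not exceeding $\lambda n$. Let $T_l(\bu,a)$ be
the degree-$l$ Taylor polynomial of $z\mapsto M(z)e_z(\bu)$ around $0$, evaluated
at $z=a$ and divided by $M(a)$. Let $Z(a)=\E\,T_L(\bu,a)$.
\end{definition}

\begin{proposition}\label{prop:monotone}
The coefficients $M_0,\dots,M_L$ are positive. Moreover,
$W\le e^{o(n)}Z(\bar a)$, and $Z(a)\le e^{o(n)}Z(\bar a)$ uniformly in
$0\le a\le\bar a$.
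\end{proposition}

\begin{proposition}\label{prop:signs}
If $b(\bu)<-(1+\xi)\ve$ and $0\le a\le\bar a$, then $T_{L-1}(\bu,a)\ge0$ and
$T_L(\bu,a)\le e_a(\bu)$.
\end{proposition}

\begin{proposition}\label{prop:circle}
On the circle $|z|=\rho$ we have $|F(z)M(z)|\le4\Omega M(\rho)$.
\end{proposition}

\subsection{Putting the ingredients together}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume \eqref{eq:assumption}. We show that $Z$ is close to $F$. This is absurd,
since $Z$ essentially increases up to $\bar a$, while $F$ decreases beyond $\ve$.

\begin{enumerate}
\item {\em Truncation.} Let
\[
    H(r)=nN(r)-L\ln r .
\]
Since $\nu(\bar a)<\lambda$, the function $H$ decreases on $(0,\bar a]$. Also
\[
    \frac{H(\rho)-H(\bar a)}n\longrightarrow
    \int_{\bar a}^{\rho}\frac{\nu(r)-\lambda}r\,dr<0 .
\]
By Proposition \ref{prop:circle} and Cauchy's estimate, the $i$-th Taylor
coefficient of $FM$ has modulus at most $4\Omega M(\rho)\rho^{-i}$. Summing over
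$i\ge L$, we get for $l\in\{L-1,L\}$ and $0<a\le\bar a$
\begin{equation}\label{eq:truncation}
    \big|\E[T_l(\bu,a);\B]-F(a)\big|
    \le\frac{4\Omega\,e^{H(\rho)-H(a)}}{1-a/\rho}\le e^{-\gamma n}\Omega .
\end{equation}
At $a=0$ the left side vanishes.

\item {\em The minimum distance.} For nonzero $\bu\in\C$ and $\ve\le a\le\rho$,
\[
    \frac{d}{da}\ln e_a(\bu)=\frac{n(b(\bu)-a)}{1-a^2}\le-n(a-\ve).
\]
Hence $G=F(a_*)$ for some $a_*\in[0,\ve]$, and
$F(\bar a)\le e^{-n(\bar a-\ve)^2/2}G$.

\item {\em A lower bound on $Z(\bar a)$.} The $L$-th Taylor coefficient of
$M(z)\,\E e_z$ is $\sum_wB_wM_{L-w}\ge0$. Therefore $Z(a)\ge\E\,T_{L-1}(\bu,a)$.
Outside $\B$ we have $T_{L-1}\ge0$. For $\bu=\bm 0$ this follows from the
positivity of $M_0,\dots,M_L$, and otherwise it is Proposition \ref{prop:signs}.
So \eqref{eq:truncation} gives $G\le Z(a_*)+e^{-\gamma n}\Omega$. Together with
Proposition \ref{prop:monotone}, this yields
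\begin{equation}\label{eq:lower}
    \Omega\le e^{o(n)}Z(\bar a).
\end{equation}

\item {\em An upper bound on $Z(\bar a)$.} By steps 1 and 2, the words of $\B$
contribute at most $e^{-\gamma n}\Omega$. By Proposition \ref{prop:signs}, each
nonzero word outside $\B$ has
$T_L(\bu,\bar a)\le e_{\bar a}(\bu)\le(1-\bar a^2)^{n/2}$. For the zero word,
Cauchy's estimate on $|z|=\lambda$ gives
\[
    T_L(\bm 0,\bar a)\le(L+1)\,\frac{M(\lambda)}{M(\bar a)}\,
    (1+\lambda)^n\Big(\frac{\bar a}\lambda\Big)^{\lambda n}.
\]
By Lemma \ref{lemma:multiplier}, $N(\lambda)-N(\bar a)=-p+O(\mu)$ and
$\ln(\bar a/\lambda)=\frac12\ln(1/p)+O(\mu/p)$. So the logarithm of the right
side, divided by $n$, is at most
\[
    -p+2p+\frac\lambda2\ln\frac1p+O(\mu)
    \le p\ln\frac ep-\frac\mu6\ln\frac1p+O(\mu)
    \le p\ln\frac ep-\frac\mu7\ln\frac1p .
\]
The zero word has probability $1/|\C|$, so by \eqref{eq:assumption} it
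contributes at most $e^{-\gamma n}$.
\end{enumerate}
Since $\Omega\ge1$, step 4 gives $Z(\bar a)\le e^{-\gamma n}\Omega$. This
contradicts \eqref{eq:lower}.
\end{proof}

\section{On Divisibility of Weights}\label{section:divisibility}

In this section we prove Proposition \ref{prop:resonance}. For a set
$I$ of coordinates, let
\[
    S_I(\bu)=\sum_{i\in I}(-1)^{u_i},\qquad
    \Phi_I(\theta)=\E\,e^{i\theta S_I},\qquad
    W_I(z)=\sum_{\substack{\bc\in\C^\perp,\ |\bc|\le m\\ \supp\bc\subset I}}z^{|\bc|}.
\]
For $z\ge0$ the function $W_I$ is nondecreasing and at least $1$. It measures how
far $S_I$ is from a sum of independent signs.

\begin{lemma}\label{lemma:moments}
Let $|I|\ge m$ and $\alpha=\sqrt{m/|I|}$.
\begin{enumerate}
    \item $\Pr\big(|S_I|\ge5\sqrt{m|I|}\big)\le e^{-m}W_I(\alpha)$.
    \item If $|\psi|\le\alpha/5$, then $|\Phi_I(\psi)|\le3e^{-|I|\psi^2/2}W_I(\alpha)$.
\end{enumerate}
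\end{lemma}
\begin{proof}
The Fourier coefficient $\widehat{S_I^{\,l}}(\bc)$ is nonnegative, and it vanishes
unless $\supp\bc\subset I$ and $|\bc|\le l$. For $\supp\bc\subset I$, expanding
$e^{\alpha S_I}$ gives
\begin{equation}\label{eq:coefficients}
    \sum_{l\ge0}\frac{\alpha^l}{l!}\,\widehat{S_I^{\,l}}(\bc)
    =(\cosh\alpha)^{|I|}(\tanh\alpha)^{|\bc|}\le e^{m/2}\alpha^{|\bc|}.
\end{equation}
Keep the term $l=m$ and sum over the dual code. This gives
\begin{equation}\label{eq:moment}
    \E\,S_I^m\le m!\,\alpha^{-m}e^{m/2}\,W_I(\alpha)\le(em|I|)^{m/2}\,W_I(\alpha).
\end{equation}
The first claim follows by Markov's inequality, since $m$ is even and
$e/25<e^{-2}$.

For the second, let $P=\sum_{l<m}(i\psi S_I)^l/l!$, and note that
$(|\psi|/\alpha)^me^{m/2}\le e^{-m}$. By Taylor's theorem and \eqref{eq:moment},
\[
    |\Phi_I(\psi)-\E P|\le\frac{\psi^m\,\E\,S_I^m}{m!}\le e^{-m}W_I(\alpha).
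\]
The coefficient of $e^{i\psi S_I}$ at $\bc$ is
$(\cos\psi)^{|I|}(i\tan\psi)^{|\bc|}$. Its modulus is at most
$e^{-|I|\psi^2/2}\alpha^{|\bc|}$. By \eqref{eq:coefficients}, it differs from
$\hat P(\bc)$ by at most $e^{-m}\alpha^{|\bc|}$. Since $\hat P$ is supported on
weights below $m$, we get $|\E P|\le(e^{-|I|\psi^2/2}+e^{-m})W_I(\alpha)$.
Finally, $|I|\psi^2/2\le m$.
\end{proof}

The next lemma is the heart of the argument. Restricting to the support of a
random codeword doubles the argument of both $\Phi$ and $W$, and in both cases the
price is a square.

\begin{lemma}\label{lemma:halving}
Let $\bv$ be uniform in $\C$ and $I'=I\cap\supp\bv$. Then for real $\theta$ and
$z\ge0$,
\[
    |\Phi_I(\theta)|^2=\E_{\bv}\,\Phi_{I'}(2\theta),
    \qquad
    \E_{\bv}\,W_{I'}(2z)\le W_I(z)^2 .
\]
\end{lemma}
\begin{proof}
By linearity, $\bu$ and $\bu+\bv$ are independent uniform codewords. Also
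$S_I(\bu)-S_I(\bu+\bv)=2S_{I'}(\bu)$. This proves the identity.

Let $\bc\in\C^\perp$. The restriction of $\bv$ to $\supp\bc$ is uniform on a
subspace. The annihilator of this subspace consists of the dual words supported in
$\supp\bc$. Hence
\[
    \Pr_{\bv}(\supp\bc\subset\supp\bv)
    \le2^{-|\bc|}\,\big|\{\bc'\in\C^\perp:\supp\bc'\subset\supp\bc\}\big| .
\]
For each such $\bc'$, the word $\bc''=\bc+\bc'$ also lies in $\C^\perp$, and
$|\bc'|+|\bc''|=|\bc|$. So $\E_{\bv}W_{I'}(2z)$ is at most a sum of
$z^{|\bc'|+|\bc''|}$ over distinct pairs $(\bc',\bc'')$ of dual words, each
supported in $I$ and of weight at most $m$. This sum is at most $W_I(z)^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:resonance}]
The first claim is Lemma \ref{lemma:moments}(1) with $I=\{1,\dots,n\}$.

For the second, let $z=\ve/10$. For $0\le l\le j$, call $I$ {\em $l$-regular} if
\[
    \Big(1-\frac1{2j}\Big)^l\le\frac{2^l|I|}n\le\Big(1+\frac1{2j}\Big)^l .
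\]
In that case $\frac12\le2^l|I|/n\le2$ and $\sqrt{m/|I|}\le2^lz$. Since
$2^j\le\ve^{-5/4}$, we also have $|I|\ge100j^2m$. We prove by downward induction
on $l$ that every $l$-regular $I$ satisfies
\begin{equation}\label{eq:induction}
    |\Phi_I(2^l\theta)|\le\tau_l\,W_I(2^lz),\qquad\text{where }\ \tau_l=3e^{-n2^l\beta^2/4}.
\end{equation}
The case $l=0$ is the proposition.

Let $l=j$. As $S_I$ is an integer, $\Phi_I(2^j\theta)=\Phi_I(2^j\beta)$. For large
$n$ we have $m\ge\ve^2n/128$, and so
\[
    |2^j\beta|\le2^{j/2}\ve/80\le\tfrac15\sqrt{m/|I|}.
\]
Now Lemma \ref{lemma:moments}(2) gives \eqref{eq:induction}.

Let $l<j$. We have $|I'|=(|I|-S_I(\bv))/2$, so $I'$ is $(l+1)$-regular unless
$|S_I(\bv)|>|I|/(2j)\ge5\sqrt{m|I|}$. By Lemma \ref{lemma:moments}(1), this
exception has probability at most $e^{-m}W_I(2^lz)$. When it occurs we use
$|\Phi_{I'}|\le1$. By Lemma \ref{lemma:halving} and the induction hypothesis,
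\[
    |\Phi_I(2^l\theta)|^2
    \le\tau_{l+1}\,\E_{\bv}W_{I'}(2^{l+1}z)+e^{-m}W_I(2^lz)
    \le(\tau_{l+1}+e^{-m})\,W_I(2^lz)^2 .
\]
Since $n2^j\beta^2/4\le m$, we have $\tau_{l+1}+e^{-m}\le3\tau_{l+1}=\tau_l^2$.
\end{proof}

\section{On Words of Negative Bias}\label{section:negative}

The minimum distance does not restrict words of negative bias. In this section we
bound their number in terms of the words of nonnegative bias, and prove
Proposition \ref{prop:negative}.

View $P_l=K_l/\sqrt{\binom nl}$ as a polynomial of degree $l$ in the bias. These
polynomials are orthonormal with respect to $\bin$. They satisfy
$P_l(-x)=(-1)^lP_l(x)$ and
\begin{equation}\label{eq:recurrence}
    xP_l=\alpha_{l+1}P_{l+1}+\alpha_lP_{l-1},\qquad \alpha_l=\frac{\sqrt{l(n-l+1)}}n .
\end{equation}
Let $t=\lfloor(1-\xi)pn\rfloor$. For $l\le t$,
\[
    \frac1n\ln\binom nl\le p\ln\frac ep-\xi p\ln\frac1p .
\]
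Since $\xi p\ge\mu$, assumption \eqref{eq:assumption} gives $\binom nl\le|\C|$.

\begin{lemma}\label{lemma:mrrw}
For $0\le l\le t$ we have $\E[P_l(b)^2;\,b<0]\le8n^2\,\Omega$.
\end{lemma}
\begin{proof}
We may assume $l\ge1$. Let $\zeta$ be the largest zero of $P_l$. By symmetry and
\eqref{eq:recurrence}, $0\le\zeta\le2\sqrt{t/n}\le\ve$. Following \cite{mrrw}, let
\[
    f(x)=\frac{P_l(x)^2}{x-\zeta}.
\]
By the Christoffel--Darboux formula, $P_l(x)/(x-\zeta)$ is a positive multiple of
$\sum_{i<l}P_i(\zeta)P_i(x)$. By interlacing, $P_i(\zeta)>0$ for $i<l$. So $f(b)$
is a product of two functions with nonnegative Fourier coefficients, and therefore
$\E f(b)\ge0$.

By orthogonality $\sum_x\bin(x)f(x)=0$. The sums of $\bin(x)|f(x)|$ over $x>\zeta$
and over $x<\zeta$ are thus equal. The possible biases are spaced $2/n$ apart, so
in at least one of the two sums every term has $|x-\zeta|\ge1/n$. Hence both sums
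are at most $n$.

For $0\le x\le\ve$, inequality \eqref{eq:mode} gives
$\Pr(b=x)\le(n+1)\bin(x)F(x)\le(n+1)\bin(x)G$. The zero word contributes
$\binom nl/((1-\zeta)|\C|)\le2$ to $\E f(b)$. Consequently
\[
    \tfrac12\E[P_l(b)^2;\,b<0]\le\E[-f(b);\,b<\zeta]\le\E[f(b);\,b>\zeta]\le2+n(n+1)G .
    \qedhere
\]
\end{proof}

\begin{lemma}\label{lemma:christoffel}
For every possible bias $x\in[0,(1+\xi)\ve]$,
\[
    \bin(x)\sum_{l\le t}P_l(x)^2\ge\exp\big(-O(\xi^{3/2}\ve^2n)\big).
\]
\end{lemma}
\begin{proof}
Let $y_l=\sqrt{\bin(x)}\,P_l(x)$, so that $\sum_{l=0}^ny_l^2=1$. Let
$t'=\lceil(1+3\xi)pn\rceil$. We first bound the sum up to $t'$.

Choose $r\in[0,1)$ with $2r/(1+r^2)=x$. Let $Y$ be binomial with $n$ trials and
success probability
\[
    \frac{r^2}{1+r^2}=\frac{1-\sqrt{1-x^2}}2\le\Big(1+\frac52\xi\Big)p .
\]
We have $e_r^2=(1+r^2)^ne_x$. So for $b(\bu)=x$, by \eqref{eq:mode} and
Cauchy--Schwarz,
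\[
    \frac1{\sqrt{n+1}}\le\frac{\sqrt{\bin(x)}\,e_r(\bu)}{(1+r^2)^{n/2}}
    =\sum_l\sqrt{\Pr(Y=l)}\;y_l
    \le\Big(\sum_{l\le t'}y_l^2\Big)^{1/2}+\sqrt{\Pr(Y>t')} .
\]
The last term is at most $e^{-\gamma n}$. Hence $\sum_{l\le t'}y_l^2\ge1/(2n)$.

It remains to see that $y_l$ grows slowly between $t$ and $t'$. In this range
$\alpha_l=(1+O(\xi))\ve/2$. With $\sigma=\min(2,2x/\ve)$, the recurrence
\eqref{eq:recurrence} reads
\[
    y_{l+1}=\sigma y_l-y_{l-1}+O(\xi)(|y_l|+|y_{l-1}|).
\]
Let $q(y,y')=y^2-\sigma yy'+y'^2$. Then $4q\ge(\sigma y-2y')^2$. Define a norm by
$\|(y,y')\|^2=q+\xi(y^2+y'^2)$. The map $(y,y')\mapsto(\sigma y-y',y)$ preserves
$q$, and it changes $\xi(y^2+y'^2)$ by
\[
    \xi\sigma y(\sigma y-2y')\le4\xi|y|\sqrt q\le2\sqrt\xi\,\|(y,y')\|^2 .
\]
The error term in the recurrence has norm $O(\sqrt\xi)\,\|(y_l,y_{l-1})\|$. So
each step multiplies the norm by at most $1+O(\sqrt\xi)$, and there are
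$O(\xi\ve^2n)$ steps. It follows that
\[
    \sum_{l\le t'}y_l^2\le O(n/\xi)\,e^{O(\xi^{3/2}\ve^2n)}\sum_{l\le t}y_l^2 .
\]
For large $n$ the polynomial factors are absorbed in the exponent.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:negative}]
Sum Lemma \ref{lemma:mrrw} over $l\le t$ and apply Lemma \ref{lemma:christoffel}.
For $-(1+\xi)\ve\le x<0$ this gives
\[
    \Pr(b=x)\le e^{O(s^{15/4}\ve^2n)}\,\Omega\,\bin(x)\le e^{\mu n/5}\,\Omega\,\bin(x).
\]
Let $-\rho\le a\le0$. The function $e_a$ is positive and has average $1$ over the
cube. So the words of $\B$ with negative bias contribute at most
$e^{\mu n/5}\Omega$ to $F(a)$. The other words have $e_a(\bu)\le1$.
\end{proof}

\section{On the Multiplier}\label{section:multiplier}

Here we prove Lemma \ref{lemma:multiplier} and Propositions
\ref{prop:monotone}--\ref{prop:circle}. We first record that $J$ is a small
perturbation. Write $\partial=z\frac d{dz}$, and let
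\[
    U=\{|z|\le\rho/2\}\cup\{|z|\le\rho:\ |\im z|\le|\re z|\}.
\]
This set is star-shaped, and its distance from the points $\rho e^{i\varphi}$ with
$g(\varphi)\ne0$ is at least $\rho/2$. So $J=O(\mu)$ and $J''=O(\mu/\rho^2)$ on
$U$. As $J'(0)=0$, we get
\begin{equation}\label{eq:J_derivatives}
    |\partial J(z)|+|\partial^2J(z)|=O(s^3|z|^2)\qquad(z\in U).
\end{equation}
The function $\varphi\mapsto\re J(re^{i\varphi})$ is even and $\pi$-periodic.
Using \eqref{eq:J_derivatives} inside $U$, and $0\le\re J\le\eta^2/10$ outside it,
we obtain for $r\le\rho$
\begin{equation}\label{eq:J_circle}
    \re J(re^{i\varphi})-J(r)=
    \begin{cases}
        O(s^3r^2\sin^2\varphi)&\text{if }|\varphi|\le\pi/4,\\
        O(s^2r^2\sin^2\varphi)&\text{for all }\varphi .
    \end{cases}
\end{equation}

\begin{proof}[Proof of Lemma \ref{lemma:multiplier}]
We have $\re(re^{i\varphi})^2=r^2-2r^2\sin^2\varphi$. With \eqref{eq:J_circle},
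this gives
\begin{equation}\label{eq:N_circle}
    \re N(re^{i\varphi})\le N(r)-\frac{\mu r}{4\rho}(1-\cos\varphi),
\end{equation}
and so $|M(z)|\le M(|z|)$. The estimates for $N$ and $\nu$ follow from
\eqref{eq:J_derivatives} and the bound $J=O(\mu)$ on $U$. So does
$\partial\nu(r)=\mu r/(4\rho)+(1+O(s^3))r^2>0$. Finally, $\cos\varphi=O(s)$ on the
support of $g$, and hence
\[
    \rho J'(\rho)=-\frac1{2\pi}\int_{-\pi}^\pi\frac{g(\varphi)}{1-\cos\varphi}\,d\varphi
    =-(1+O(s))\mu .
\]
Therefore
\[
    \lambda=\frac\mu4+\frac{\rho^2}2-\mu+O(s\mu+\ve^4)=2p-\frac\mu2+O(s\mu+\ve^4).
    \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:monotone}]
For $1\le l\le L$, define $r_l\in(0,\rho]$ by $n\nu(r_l)=l$. With $r=r_l$,
\[
    M_l=\frac{M(r)}{2\pi r^l}\int_{-\pi}^\pi e^{l\Theta(\varphi)}d\varphi,
    \qquad
    \Theta(\varphi)=\frac{N(re^{i\varphi})-N(r)}{\nu(r)}-i\varphi .
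\]
Here $\Theta(0)=\Theta'(0)=0$, and $\Theta''(0)$ is real. With constants that do
not depend on $n$, the quantity $\nu(r)$ is comparable to $r$, and a constant times
$|z|$ bounds $N(z)-N(0)$ on the disc and $\partial^2N,\partial^3N$ on $U$. In view
of \eqref{eq:N_circle}, Lemma \ref{lemma:laplace} applies with $X=l$ and $A=1$. So
there is an $l_0$, independent of $n$, such that
\begin{equation}\label{eq:M_lower}
    M_l\ge\gamma n^{-1/2}M(r_l)\,r_l^{-l}\qquad(l_0\le l\le L).
\end{equation}
For $l<l_0$, the ratio $M_l/M_0$ is a polynomial in $n$ with leading term
$(nN'(0))^l/l!$, and $N'(0)>0$. This proves positivity.

Now write
\[
    Z(a)=\sum_{w\le L}B_w\,\omega_w(a),\qquad
    \omega_w(a)=\frac{a^w}{M(a)}\sum_{i\le L-w}M_ia^i ,
\]
and recall that $H(r)=nN(r)-L\ln r$ decreases on $(0,\bar a]$. Cauchy's estimate
$M_i\le M(r)r^{-i}$ gives
\begin{equation}\label{eq:omega_upper}
    \omega_w(a)\le(L+1)\,r^we^{H(r)-H(a)}\qquad\text{for every }0<r\le a\le\bar a .
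\end{equation}
In the other direction, for every $w\le L$ there is an $r_*\in(0,\bar a]$ with
\begin{equation}\label{eq:omega_lower}
    \omega_w(\bar a)\ge e^{-o(n)}\,r_*^we^{H(r_*)-H(\bar a)}\ge e^{-o(n)}r_*^w,
\end{equation}
uniformly in $w$. To see this, put $l=L-w$ and keep a single term of the sum.
\begin{itemize}
    \item If $l<l_0$, keep $i=0$ and take $r_*=1/n$.
    \item If $l_0\le l\le n\nu(\bar a)$, keep $i=l$, take $r_*=r_l$, and use
    \eqref{eq:M_lower}.
    \item If $l>n\nu(\bar a)$, keep $i=\lfloor n\nu(\bar a)\rfloor$ and take
    $r_*=\bar a$. Here $r_i\le\bar a$ and $r_i\to\bar a$, so \eqref{eq:M_lower}
    gives $M_i\bar a^i\ge e^{-o(n)}M(\bar a)$.
\end{itemize}
Apply \eqref{eq:omega_upper} with $r=\min(a,r_*)$, and compare with
\eqref{eq:omega_lower}. Since $H(a)\ge H(\bar a)$, we get
$\omega_w(a)\le e^{o(n)}\omega_w(\bar a)$. By continuity this also holds at $a=0$.
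As $B_w\ge0$, it follows that $Z(a)\le e^{o(n)}Z(\bar a)$.

If $w\le m$, then $l\ge\ve^2n/4>n\nu(\ve/10)$, and so $r_*\ge\ve/10$. Now
\eqref{eq:omega_lower} gives $W\le e^{o(n)}Z(\bar a)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:signs}]
For $a=0$ all three quantities equal $1$, so let $a>0$. Let $l\in\{L,L+1\}$. For
$0<r<\rho$ with $r\ne a$, Cauchy's formula gives
\[
    T_{l-1}(\bu,a)=e_a(\bu)\,\mathbf 1_{[a<r]}-\frac{V_l}{M(a)},\qquad
    V_l=\frac1{2\pi i}\oint_{|z|=r}M(z)e_z(\bu)\Big(\frac az\Big)^l\frac{dz}{z-a}.
\]
In particular $V_l$ is real. Since $L$ is odd, it suffices to find, for each $l$,
a radius $r$ such that $(-1)^lV_l>0$.

Let $x=-b(\bu)$. Then $M(-z)e_{-z}(\bu)=e^{n\Lambda(z)}$, where
\[
    \Lambda(z)=N(-z)+x\artanh z+\tfrac12\ln(1-z^2)
    =xz-\frac{z^2}4+J(z)+\sum_{i\ge1}E_iz^i .
\]
As $x\ge\ve$ and $\ve^2\le s^3$, the real coefficients $E_i$ satisfy
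\[
    \sum_ii^2|E_i|r^i=O(\mu r/\rho+\rho^2r^2+xr^3)=O(s^3xr)\qquad(0<r\le\ve).
\]
In this range of $r$ we have $x-r\ge\xi x/2$, which is much larger than $s^3x$.
Let $\iota=\partial\Lambda$. By \eqref{eq:J_derivatives},
\[
    \iota(r)=(1+O(s^3))\,xr-r^2/2,\qquad
    \partial\iota(r)=(1+O(s^3))\,xr-r^2>0 .
\]
Thus $\iota(\ve)>\ve^2/2>l/n$ and $\iota(r)\le2r$. So $n\iota(r_0)=l$ for some
$r_0\in[\ve^2/8,\ve]$. Choose $r\in\{r_0,\,r_0-2n^{-2}\}$ with $|r-a|\ge n^{-2}$.
Then $n\iota(r)-l=O(1/n)$. The substitution $z=-re^{i\varphi}$ gives
\[
    V_l=\Big(-\frac ar\Big)^l\,\frac{e^{n\Lambda(r)}}{2\pi}
    \int_{-\pi}^\pi e^{n\Theta(\varphi)}A(\varphi)\,d\varphi,
\]
where
\[
    \Theta(\varphi)=\Lambda(re^{i\varphi})-\Lambda(r)-i\iota(r)\varphi,\qquad
    A(\varphi)=e^{i(n\iota(r)-l)\varphi}\,\frac{re^{i\varphi}}{re^{i\varphi}+a}.
\]
Put $y=1-\cos\varphi$. Using $1-\cos(i\varphi)\le i^2y$ for positive integers $i$,
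we find
\[
    \re\Theta(\varphi)=-r(x-r)y-\frac{r^2y^2}2
    +\big(\re J(re^{i\varphi})-J(r)\big)+O(s^3xry).
\]
By \eqref{eq:J_circle}, the term with $J$ is $O(s^3xry)$ when $|\varphi|\le\pi/4$,
and it is at most $r^2y^2/2$ otherwise. So $\re\Theta(\varphi)\le-\xi xry/4$.

Next, $\Theta(0)=\Theta'(0)=0$ and $\Theta''(0)$ is real. The function $\Theta$ is
bounded, and so are its first three derivatives on $|\varphi|\le\pi/4$, uniformly
in $x$ and $n$. Also $|A|\le n^2$ and $A(0)=r/(r+a)\in[\gamma,1]$, and $A'$ is
bounded on $|\varphi|\le1$. Lemma \ref{lemma:laplace} with $X=n$ now shows that the
integral is positive.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:circle}]
Let $z=\rho e^{i\varphi}$ and $D=(|1+z|+|1-z|)/2$. Since
$|1-z^2|^2=(1-\rho^2)^2+4(\im z)^2$,
\[
    D^2=\frac{1+\rho^2+|1-z^2|}2\le1+\frac{(\im z)^2}{1-\rho^2}.
\]
By Definition \ref{def:multiplier}, it follows that
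\begin{equation}\label{eq:DM}
    D^n|M(z)|\le M(\rho)\exp\Big(ng(\varphi)-\frac{\mu n}4(1-\cos\varphi)\Big).
\end{equation}

Suppose first that $g(\varphi)=0$. Define $a$ by $|1\pm z|=D(1\pm a)$. Then
$|a|\le\rho$, the sign of $a$ is that of $\cos\varphi$, and $|F(z)|\le D^nF(a)$.
If $\cos\varphi\ge0$, then $F(a)\le\Omega$. If $\cos\varphi<0$, then
$F(a)\le e^{\mu n/4}\Omega$ by Proposition \ref{prop:negative}. In both cases
\eqref{eq:DM} gives the claim.

Suppose now that $g(\varphi)>0$. By complex conjugation we may assume
$|\varphi-\pi/2|\le\varphi_0$. Consider the entire function
$f(\zeta)=\E[e^{\zeta nb(\bu)};\B]$. On the disc $|\zeta-i\ve|\le\eta$,
Proposition \ref{prop:negative} and the definition of $G$ give
\[
    |f(\zeta)|\le(\cosh\re\zeta)^nF(\tanh\re\zeta)\le e^{n(\eta^2/2+\mu/4)}\,\Omega .
\]
If $\theta$ is real and $|\theta-\ve|\le\eta$, then \eqref{eq:window} gives
$\eta\le|\theta-2\pi k/2^j|\le\ve s/80$. Every codeword outside $\B$ has
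$|b|\ge\ve/2$. So Proposition \ref{prop:resonance} yields
\[
    |f(i\theta)|\le3e^{-n\eta^2/4}W+e^{-m}W\le4e^{-n\eta^2/4}\,\Omega .
\]
Apply \eqref{eq:two_constants} to the left and right halves of the disc. Since
$\mu=O(s\eta^2)$,
\[
    |f(\zeta)|\le4e^{-n\eta^2/8+\mu n/24}\,\Omega\le4e^{-n\eta^2/10}\,\Omega
    \qquad\text{for }|\zeta-i\ve|\le\eta/10 .
\]
The point $\zeta=\artanh z$ lies in this smaller disc, because
\[
    |\zeta-i\ve|\le\rho\varphi_0+(\rho-\ve)+O(\ve^3)\le\frac{\ve s}{4000}=\frac\eta{10}.
\]
Finally, $F(z)=(1-z^2)^{n/2}f(\artanh z)$ and $|1-z^2|^{1/2}\le D$. Hence
$|F(z)|\le4D^ne^{-n\eta^2/10}\Omega$. As $g\le\eta^2/10$, the claim again follows
from \eqref{eq:DM}.
\end{proof}

\appendix

\section{Appendix}

\subsection{Proof for Section \ref{section:preliminaries}}

\begin{proof}[Proof of Lemma \ref{lemma:laplace}]
Letting $\varphi\to0$ in the hypotheses shows that $v\ge1/Q$. The range
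$|\varphi|>X^{-2/5}$ contributes at most $2\pi X^3\exp(-X^{1/5}/Q)$ in modulus. In
the remaining range, $e^{X\Theta}A=A(0)e^{-Xv\varphi^2}(1+o(1))$ as $X\to\infty$,
at a rate that depends only on $Q$. The integral therefore equals
$(1+o(1))A(0)\sqrt{\pi/(Xv)}$, and $A(0)\sqrt{\pi/v}\ge\sqrt\pi\,Q^{-3/2}$.
\end{proof}

\subsection{Delsarte's Exponent at Low Rate}

We verify \eqref{eq:lp_vs_mrrw}. It is used only to compare Theorem \ref{thm:main}
with Delsarte's program. For $0<\kappa<1$, let $K,E$ be the complete elliptic
integrals of the first and second kind with modulus $\kappa$. Let $K'$ be the
integral of the first kind with modulus $\sqrt{1-\kappa^2}$. The main theorem of
\cite{salmon} gives, for $\frac12-\frac1\pi<\delta<\frac12$, the parametrization
\[
    \delta=\frac12-\frac{E-(1-\kappa^2)K}{\pi\kappa},\qquad
    \RR_{\LP}(\delta)\ln2=\frac{\ln2}2-\frac{\ln\kappa}4-\frac{(1-\kappa^2)KK'}{2\pi}.
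\]
Let $\ell=\ln(4/\kappa)$. As $\kappa\to0$,
\[
    K=\frac\pi2\Big(1+\frac{\kappa^2}4\Big)+O(\kappa^4),\quad
    E=\frac\pi2\Big(1-\frac{\kappa^2}4\Big)+O(\kappa^4),\quad
    K'=\ell+\frac{\kappa^2}4(\ell-1)+O(\kappa^4\ell).
\]
Hence $\ve=1-2\delta=\kappa/2+O(\kappa^3)$, and with $p=\ve^2/4$,
\[
    \RR_{\LP}(\delta)\ln2=\frac{\kappa^2}{16}(2\ell+1)+O(\kappa^4\ell)
    =p\ln\frac ep+O\big(\ve^4\log(1/\ve)\big).
\]
Comparing with \eqref{eq:mrrw_expansion} gives \eqref{eq:lp_vs_mrrw}.

\end{document}
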